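\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\phi}{\varphi}
\newcommand{\dfn}[1]{\textbf{\textit{#1}}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\mem}[1]{\mathfrak{M}_{#1}}
\newcommand{\Ts}{\mathsf{Ts}}
\newcommand{\Can}{\mathsf{Can}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Total space in bounded-depth Frege is superlinear}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Refuting a CNF in $N$ variables can take total space $\Omega(N^2)$ in Resolution, while total space $O(N)$ always suffices in Frege. We study the bounded-depth Frege systems, which lie between the two. For every constant $d$, we show that depth-$d$ Frege refutations of the Tseitin $3$-CNFs on expanders need total space $N^{1+1/(2d+1)-o(1)}$, however long they are. Every unsatisfiable CNF has a depth-$d$ refutation in total space $N^{1+O(1/d)}$, so the worst-case total space at large constant depth $d$ is $N^{1+\Theta(1/d)}$.

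The main new tool is a simulation that applies to every CNF. A depth-$d$ refutation in total space $L$ can be turned into a bounded-depth refutation with only $\exp(O(L^{1-1/(2d+2)}\log NL))$ lines, each of polynomial size. We also show that such refutations of Tseitin formulas on expanders need $\exp(N/\mathrm{polylog}\,N)$ lines.
\end{abstract}

\section{Introduction}

The memory needed to verify a propositional proof has been studied since the work of Esteban and Tor\'an \cite{ET01} and of Alekhnovich, Ben-Sasson, Razborov and Wigderson \cite{ABRW02}. The verifier may load a clause of the input, apply an inference rule to formulas in memory, or erase formulas. The \emph{total space} of a refutation is the largest combined size of the formulas held at one time. Unlike measures that count clauses or monomials, it can be compared across proof systems.

Total space is understood at both ends of the Frege hierarchy. In Resolution, $O(N^2)$ suffices for every unsatisfiable CNF in $N$ variables. A matching lower bound was proved in \cite{ABRW02} for a formula of exponential size, and by Bonacina, Galesi and Thapen \cite{BGT14} for random $k$-CNFs with $k\ge4$. Bennett, Bonacina, Galesi, Huynh, Molloy and Wollan \cite{BBG17}, whose paper is our starting point, obtained it for random $3$-CNFs. Bonacina \cite{Bon16} then derived quadratic bounds from width alone, and Galesi, Ko\l odziejczyk and Thapen \cite{GKT19} simplified his proof. In unrestricted Frege, on the other hand, total space $O(N)$ always suffices \cite{ABRW02}.

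This leaves the question of whether superlinear memory is special to very weak systems or persists at every constant depth. Razborov \cite{Raz16} related total space in general systems to Resolution depth, and there are lower bounds on the number of lines or terms in memory at depth two \cite{BN11,PR22}. To our knowledge, however, no superlinear lower bound on total space was known for depth-$d$ Frege with $d\geq 2$, for any CNF.

\paragraph{Results.}
Let $\phi$ be a Tseitin formula on a $3$-regular expander with $N$ edges. This is a $3$-CNF with $N$ variables and $O(N)$ clauses. We prove that, for every constant $d$, each depth-$d$ Frege refutation of $\phi$ has total space at least
\[
N^{1+\frac1{2d+1}}\big/(\log N)^{O(1)}
\]
(Theorem \ref{thm:main}). Conversely, total space $O(N^{1+1/r})$ suffices for every unsatisfiable CNF at depth $r+O(1)$ (Proposition \ref{prop:upper}). So the exponent is $1+\Theta(1/d)$, and no constant depth is optimal for total space.

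The lower bound comes from a general relation between space and length. A refutation in total space $L$ never needs to repeat a memory configuration, so it can be shortened to $\exp(O(L\log N))$ lines. We show that at constant depth the exponent can be made polynomially smaller than $L$.

\begin{theorem}[from space to length]\label{thm:compress}
Fix $d\ge1$. Suppose that a CNF $\phi$ in $N\ge 2$ variables has a depth-$d$ Frege refutation in total space $L$. Then $\phi$ has a Frege refutation of depth $d+O(1)$ with at most
\[
\exp\Big(O\big(L^{1-\frac1{2d+2}}\log (NL)\big)\Big)
\]
lines, each of size $(NL)^{O(1)}$.
\end{theorem}

To apply it we need a length lower bound of $\exp(N^{1-o(1)})$ for refutations with lines of polynomial size. Bounds for such refutations were introduced by Pitassi, Ramakrishnan and Tan \cite{PRT21} and improved by H\aa stad and Risse \cite{HR22}; see also \cite{Has23}. Those results concern grids, where the exponent is at most about $\sqrt N$, and \cite{HR22} suggests expanders as the way to go further. We prove the bound $\exp(N/(\log N)^{O(1)})$ on every $3$-regular expander (Theorem \ref{thm:length}).

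\paragraph{Outline of the paper.}
Section \ref{sec:prelim} fixes the proof system and the space model, and states the two known results that we use.

Section \ref{sec:compress} proves Theorem \ref{thm:compress}. If $\phi$ has no short refutation, we extract from the sequence of memory configurations a deep binary tree, which we call an \emph{alternating tree}. We then show that each leaf of this tree has a description that is too short. Passing to extremal intervals of time is an idea from \cite{GKT19}. Here the intervals are chosen to satisfy a H\"older condition, which lets us control exponentially many configurations at once. The division of gates into big and small by depth-dependent thresholds follows Chaudhuri and Radhakrishnan \cite{CR96}, whose method was applied to Frege proofs in \cite{GT24}.

Section \ref{sec:length} proves the length lower bound. It follows the plan of \cite{PRT21}, combining evaluations \cite{PBI93,KPW95} with a multi-switching lemma \cite{IMP12,Has14}. Our restrictions are matchings in a blow-up of an expander. Reducing a matching principle to Tseitin formulas on expanders goes back to Ben-Sasson \cite{Ben02}. The switching lemma is proved in Appendix \ref{app:switch}.

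Section \ref{sec:main} deduces the space lower bound. The upper bound is proved in Appendix \ref{app:upper}.

\section{Preliminaries}\label{sec:prelim}

Formulas are built from variables and the constant $\bot$ with $\neg$ and binary $\vee$. The \dfn{size} of a formula is its number of occurrences of variables and constants. A \dfn{disjunction} is a formula whose main connective is $\vee$. Its \dfn{inputs} are its maximal subformulas that are not disjunctions. Variables and $\bot$ have \dfn{depth} $0$, the formula $\neg A$ has the depth of $A$, and the depth of a disjunction is one more than the largest depth of its inputs. Logarithms are in base $2$.

We fix a \dfn{Frege system}, that is, a finite, sound and implicationally complete set of schematic rules. A \dfn{refutation} of a CNF $\phi$ is a sequence $\mem0,\dots,\mem T$ of sets of formulas, the \dfn{memory configurations}, with $\mem0=\emptyset$ and $\bot\in\mem T$. Each $\mem{t+1}$ arises from $\mem t$ in one of three ways: by adding a clause of $\phi$, by adding a formula inferred by a rule from formulas of $\mem t$, or by erasing formulas. The added formulas are the \dfn{lines}. The refutation has \dfn{depth} $d$ if all its lines have depth at most $d$. Its \dfn{total space} is the maximum over $t$ of the sum of the sizes of the formulas in $\mem t$.

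We assume that no clause repeats a variable. We may also assume that only variables of $\phi$ occur in a refutation, since any other variable can be replaced by $\bot$. Implicit constants may depend on the Frege system, on the depth, and on the expansion constant defined next.

A graph is an \dfn{$\eta$-expander} if every set $U$ of at most half of its vertices has at least $\eta|U|$ outgoing edges. Let $H$ be a connected $3$-regular graph and let $\chi:V(H)\to\{0,1\}$ have odd sum. The \dfn{Tseitin formula} $\Ts(H,\chi)$ has a variable $x_e$ for each edge $e$. For each vertex $y$ it has four clauses of width $3$ expressing $\sum_{e\ni y}x_e\equiv\chi(y)\pmod 2$. It is unsatisfiable.

The first result we use is the width lower bound of \cite{BW01}, in the form given by \cite{AD08}.

\begin{theorem}[\cite{BW01,AD08}]\label{thm:width}
For each $\eta>0$ there is $\delta>0$ such that the following holds for every $3$-regular $\eta$-expander $G$ on $n$ vertices, with $n$ large, and every odd $\chi$. There is a non-empty family of partial assignments such that no member falsifies a clause of $\Ts(G,\chi)$, every sub-assignment of a member is a member, and every member of size less than $\delta n$ extends within the family to any given variable.
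\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{CN19}}, improving \cite{KR96}]\label{thm:minor}
For each $\eta>0$ there is $\delta>0$ such that a $3$-regular $\eta$-expander with $N$ edges contains as a minor every graph with at most $\delta N/\log N$ vertices and edges.
\end{theorem}

\section{From small space to small length}\label{sec:compress}

In this section we prove Theorem \ref{thm:compress}. Fix a depth-$d$ refutation of $\phi$ in total space $L$, and let $S=L+2\geq 3$. Throughout the section we cancel all double negations, which does not increase depth. If $\mem t=\{A_1,\dots,A_m\}$, let
\[
f_t=\neg(\bot\vee\bot\vee\neg A_1\vee\dots\vee\neg A_m).
\]
This formula expresses the conjunction of $\mem t$. It has size at most $S$ and depth at most $d+1$. We write $f^1=f$ and $f^0=\neg f$.

In Polish notation, a sequence of formulas of total size $s$ uses at most $4s$ symbols. So there are at most $(N+4)^{4s}$ sequences of total size at most $s$. After deleting the parts of $f_0,\dots,f_T$ between repetitions, we may assume that
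\begin{equation}\label{eq:T}
T\le (N+4)^{4S}.
\end{equation}

\subsection{Records}

Let $K=S^{1/(d+1)}$ and $B=\lfloor (d+1)S/K\rfloor$. Fix $f=f_t$ and call its maximal disjunctions \emph{gates}. We define the \dfn{big} gates from the top down. The top gate is big. If $\neg g$ is an input of a big gate, and $g$ is a gate of depth $h$ and size greater than $K^h$, then both $g$ and the input $\neg g$ are big. All other inputs of big gates are \dfn{small}. The small inputs are disjoint, so there are at most $S$ of them.

\begin{definition}[record]
A sequence $\Psi$ of formulas \dfn{serves} a big gate if it contains a small input of that gate. A formula is \dfn{fresh} for $\Psi$ if it is a small input of a big gate that $\Psi$ does not serve. A \dfn{record} for $f$ is a sequence in which each formula is fresh for the sequence preceding it.
\end{definition}

\begin{lemma}\label{lem:record}
Every record has total size at most $B$, and hence length at most $B$.
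\end{lemma}

\begin{proof}
Charge each formula to a big gate that it is the first to serve. A small input of a gate of depth $h$ has size at most $K^{h-1}$. So the top gate is charged at most $K^d=S/K$. For each $1\le h\le d$, the other big gates of depth $h$ are disjoint. There are at most $S/K^h$ of them, and together they are charged at most $S/K$.
\end{proof}

Suppose that all formulas of a record $\Psi$ are true and all formulas fresh for $\Psi$ are false. Then each served gate is true, and each other big gate equals the disjunction of its big inputs. Working upwards, this determines a value for $f$. We denote it by $\val_f(\Psi)$.

\subsection{Positions and their cost}

Let $k$ be the least positive integer such that
\begin{equation}\label{eq:k}
2^{\lfloor k/2\rfloor}>(N+4)^{4B}\,2^{B+1}\,k^B .
\end{equation}
Then $k=O(B\log (NS))$. Let $q=3k+B+S+10$.

A \dfn{position} is a set of at most $q$ formulas, each a subformula of some $f_t$ or the negation of one. As in the game of \cite{PB95}, it stands for the assertion that all its members are true. Every set considered below has at most $q$ members. We write
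\[
P+A=P\cup\{A\},\qquad P[a,b]=P\cup\{f_a,\neg f_b\}.
\]
The collection $\RR_0$ of \dfn{basic positions} consists of:
\begin{enumerate}
\item all positions $\{A,\neg A\}$;
\item the positions $\{\neg f_0\}$ and $\{f_T\}$, and $\{f_t,\neg f_{t+1}\}$ for $t<T$;
\item for each $f=f_t$ and each record $\Psi$ for $f$, the position
\[
\Psi\cup\{\neg\lambda:\lambda\text{ is fresh for }\Psi\}\cup\{f^{1-\val_f(\Psi)}\}.
\]
\end{enumerate}

\begin{definition}[cost]
A \dfn{stock} is a collection $\RR\supseteq\RR_0$ of positions. It \dfn{refutes} $P$ if some member of $\RR$ is a subset of $P$. A \dfn{step} adds to the stock a position $P$ such that, for some $A$, both $P+A$ and $P+\neg A$ are already refuted. The \dfn{cost} $c_\RR(P)$ is one plus the least number of steps, starting from $\RR$, after which $P$ is refuted.
\end{definition}

\begin{lemma}\label{lem:translate}
The CNF $\phi$ has a refutation of depth $d+O(1)$ with $c_{\RR_0}(\emptyset)\cdot(qS)^{O(1)}$ lines, each of size $(qS)^{O(1)}$.
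\end{lemma}

\begin{proof}
Represent $P$ by the line $\bot\vee\bigvee_{A\in P}\neg A$. A substitution instance of a fixed sound inference takes $O(1)$ lines and adds $O(1)$ to the depth. So disjunctions can be weakened and rearranged with polynomially many lines.

The line of each basic position has a derivation from $\phi$ of size $(qS)^{O(1)}$ and depth $d+O(1)$. For $\{f_t,\neg f_{t+1}\}$ we use rearrangements together with at most one clause of $\phi$ or one rule. (After cancelling double negations, an instance of a rule is still an instance of one of finitely many sound rules.) For a position of the third kind we derive the values of the big gates from the bottom up. The other cases are immediate. Finally, a step is simulated by two weakenings and a cut.
\end{proof}

It may help to think of $c_\RR(P)$ as a substitute for the number of assignments satisfying $P$, where each move of the refutation eliminates at most one assignment. Its main properties are the following.

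\begin{lemma}\label{lem:cost}
Let $\RR$ be a stock and $c=c_\RR$.
\begin{enumerate}
\item[(i)] If $P\subseteq P'$, then $c(P')\le c(P)$.
\item[(ii)] $c(P)\le c(P+A)+c(P+\neg A)$.
\item[(iii)] If $\RR'$ arises from $\RR$ by $m$ steps, then $c_{\RR'}(P)\ge c(P)-m$.
\item[(iv)] Let $t_0<\dots<t_m$ with $m\geq1$, and let $y=\sum_{i=1}^m c(P[t_{i-1},t_i])$. Fewer than $y$ steps suffice to refute all the positions $P[t_0,t_i]$ together. The same holds for all the positions $P[t_i,t_m]$. In particular $c(P[t_0,t_m])\le y$, and $c(P[a,b])\le b-a$ whenever $a<b$.
\end{enumerate}
\end{lemma}

\begin{proof}
A step remains legal when the stock grows, which gives (i)--(iii). For (iv), first refute all the positions $P[t_{i-1},t_i]$, using at most $y-m$ steps. Then add $P[t_0,t_i]$ for $i=2,\dots,m$, each by one step with $A=f_{t_{i-1}}$. The positions $P[t_i,t_m]$ are treated symmetrically. The last claim holds because $c(P[t,t+1])=1$.
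\end{proof}

By (ii) and the basic positions $\{\neg f_0\}$ and $\{f_T\}$, we have
\begin{equation}\label{eq:root}
c_{\RR_0}(\emptyset)\le c_{\RR_0}(\emptyset[0,T])+2.
\end{equation}
In particular all costs are finite.

\subsection{Alternating trees}

Let $Z=(2S)^{B+1}$. In a complete binary tree, the leaves have height $0$.

\begin{definition}[alternating tree]\label{def:tree}
An \dfn{alternating tree} is a complete binary tree in which each leaf $v$ carries a time $t_v$, a stock $\RR_v$ and a position $P_v$, such that:
\begin{enumerate}
\item $|P_v|\le 3k$ and $c_{\RR_v}(P_v)\ge Z$;
\item if $u$ is a leaf in the left subtree and $v$ is a leaf in the right subtree of a node of height $h$, then $\RR_v$ refutes $P_v+f_{t_u}^{\,h\bmod 2}$.
\end{enumerate}
\end{definition}

Thus the positions on the right of a node force the value of all the configurations on its left, and the forced value alternates with the height. We first show that such a tree cannot be deep. This is where bounded depth is used, through Lemma \ref{lem:record}.

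\begin{lemma}\label{lem:notree}
There is no alternating tree of height $k$.
\end{lemma}

\begin{proof}
Suppose there is one. Say that a leaf $v$ \emph{accepts} a sequence $\Psi$ of length $s$ if
\[
c_{\RR_v}(P_v\cup\Psi)\ge(2S)^{B+1-s}.
\]
This notion depends only on $v$ and $\Psi$. Every leaf accepts the empty sequence.

\medskip\noindent\emph{Claim.} Let $\Psi$ be a record for $f$. Suppose that $v$ accepts $\Psi$ and that $\RR_v$ refutes $P_v+f^{\val_f(\Psi)}$. Then $v$ accepts $(\Psi,\lambda)$ for some $\lambda$ that is fresh for $\Psi$.

\medskip
To see this, let $s\le B$ be the length of $\Psi$ and let $Q=P_v\cup\Psi$. Apply Lemma \ref{lem:cost}(ii) first to $f$ and then to each fresh formula in turn. The case $f^{\val_f(\Psi)}$ has cost $1$ by assumption. The case in which $f$ has the other value and all fresh formulas are false includes a basic position, so it also has cost $1$. Hence
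\[
c_{\RR_v}(Q)\le 2+\sum_{\lambda\text{ fresh}}c_{\RR_v}(Q+\lambda).
\]
If the claim failed, this would be at most $2+S(2S)^{B-s}<(2S)^{B+1-s}$, a contradiction.

\medskip
We now associate a short transcript with each leaf $u$. Let $f=f_{t_u}$, and let $u(h)$ be the ancestor of $u$ of height $h$. We construct records $\Psi_0,\Psi_1,\dots$ for $f$, heights $0=h_0<h_1<\cdots$, and leaves $v_0,v_1,\dots$, such that $v_i$ lies below $u(h_i)$ and accepts $\Psi_i$. Start with $\Psi_0$ empty and $v_0=u$.

Given $\Psi_i$ and $h_i$, put $b_i=\val_f(\Psi_i)$. Let $h_{i+1}$ be the least $h>h_i$ such that
\begin{itemize}
\item $h\equiv b_i\pmod 2$,
\item $u$ is in the left subtree of $u(h)$, and
\item some leaf in the right subtree of $u(h)$ accepts $\Psi_i$.
\end{itemize}
Let $v_{i+1}$ be such a leaf. By Definition \ref{def:tree} and the Claim, $v_{i+1}$ accepts a record $\Psi_{i+1}=(\Psi_i,\lambda_{i+1})$. If there is no such $h$, we stop and put $s=i$ and $h_{s+1}=k+1$. By Lemma \ref{lem:record} we stop with $s\le B$.

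The \emph{transcript} of $u$ consists of $\Psi_s$, the bits $b_0,\dots,b_s$ and the heights $h_1,\dots,h_s$. Since $\Psi_s$ has total size at most $B$, there are at most $(N+4)^{4B}2^{B+1}k^B$ transcripts.

Given the transcript, we try to follow the path from the root to $u$. Suppose that $u(h)$ is known. If $h$ is one of $h_1,\dots,h_s$, the path goes left. Otherwise $h_i<h<h_{i+1}$ for some $i$. If moreover $h\equiv b_i\pmod2$, then
\begin{quote}
the path goes right if and only if some leaf in the right subtree of $u(h)$ accepts $\Psi_i$.
\end{quote}
Indeed, if the path goes right, then $v_i$ is such a leaf. If it goes left, there is no such leaf, by the minimality of $h_{i+1}$.

So the direction is undetermined only when $h_i<h<h_{i+1}$ and $h\not\equiv b_i\pmod 2$. No two such heights are consecutive. Hence at most $2^{\lceil k/2\rceil}$ leaves share a transcript. As there are $2^k$ leaves, this contradicts \eqref{eq:k}.
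\end{proof}

Next we build alternating trees from positions of large cost. We build the left subtree first, and then spend steps to make the position on the right force all the configurations chosen on the left. This is affordable if the chosen times are strongly clustered, which we measure as follows. Put
\[
\gamma=S^{-1/(2d+2)},\qquad C=\lceil 2\cdot16^{1/\gamma}\rceil .
\]
For an interval of times $I=[a,b]$ let $|I|=b-a$. For a set of times $X=\{s_0<\dots<s_m\}$ let $\Var(X)=\sum_{i=1}^m(s_i-s_{i-1})^\gamma$. For non-empty $X,Y\subseteq I$ we have
\begin{equation}\label{eq:var}
\Var(X\cup Y)\le\Var(X)+\Var(Y)+|I|^\gamma.
\end{equation}
The reason is that the gap after a non-maximal element of $X$ or of $Y$ can only shrink in the union, and at most one other gap occurs.

\begin{lemma}\label{lem:tree}
Let $0\le h\le k$. Let $\RR$ be a stock, $P$ a position with $|P|\le 3(k-h)$, and $I$ an interval. Suppose that for some $a<b$ in $I$,
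\[
c_\RR(P[a,b])\ge (4C)^h\,Z\,(b-a)^\gamma .
\]
Then there is an alternating tree of height $h$ such that $\RR_v\supseteq\RR$, $P_v\supseteq P$ and $t_v\in I$ for every leaf $v$, and the set $X$ of its times satisfies $\Var(X)\le2|I|^\gamma$.
\end{lemma}

\begin{proof}
We use induction on $h$. For $h=0$, take a single leaf carrying $a$, $\RR$ and $P$.

Let $h\ge1$ and write $c=c_\RR$. Choose $a<b$ in $I$ maximizing $c(P[a,b])/(b-a)^\gamma$. Put $P^*=P[a,b]$ and $x=c(P^*)$. By maximality and Lemma \ref{lem:cost}(i),
\begin{equation}\label{eq:holder}
c(P^*[s,t])\le x\Big(\frac{t-s}{b-a}\Big)^{\gamma}\qquad\text{for all }a\le s<t\le b.
\end{equation}
By Lemma \ref{lem:cost}(iv) we have $b-a\ge x\ge4C$. So we can choose $a=a_0<a_1<\dots<a_C=b$ such that each piece $J_j=[a_j,a_{j+1}]$ has length at most $2(b-a)/C$. Then
\begin{equation}\label{eq:piece}
|J_j|^\gamma\le(b-a)^\gamma/16.
\end{equation}
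The induction hypothesis applies to $(\RR',P',J_j)$ whenever $|P'|\le|P|+3$ and $c_{\RR'}(P'[a_j,a_{j+1}])\ge x/(4C)$. Assume first that $h$ is even.

\emph{The left subtree.} We have $c(P^*+f_a)=x$ and $c(P^*+f_b)=1<x/2$. Let $i\geq 1$ be the least index with $c(P^*+f_{a_i})<x/2$. By Lemma \ref{lem:cost}(ii),
\[
c(P^*[a_0,a_i])=c(P^*+\neg f_{a_i})>x/2.
\]
By Lemma \ref{lem:cost}(iv) and the minimality of $i$, there is $j<i$ with
\[
c(P^*[a_j,a_{j+1}])\ge\frac{x}{2C}\qquad\text{and}\qquad c(P^*+f_{a_j})\ge\frac x2 .
\]
The left subtree is the tree of height $h-1$ given by induction for $(\RR,P^*,J_j)$. Let $X_0\subseteq J_j$ be its set of times.

\emph{The right subtree.} By \eqref{eq:var} and \eqref{eq:piece},
\[
\Var(X_0\cup\{a_j\})\le3|J_j|^\gamma\le\tfrac3{16}(b-a)^\gamma .
\]
Apply Lemma \ref{lem:cost}(iv) to $P^*$ and the times in $X_0\cup\{a_j\}$, and bound each term by \eqref{eq:holder}. After at most $3x/16$ steps we reach a stock $\RR'$ that refutes $P^*[a_j,t]$ for every $t\in X_0$. (For $t=a_j$ no step is needed.) Put $P'=P^*+f_{a_j}$. Then
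\begin{equation}\label{eq:forced}
\RR'\text{ refutes }P'+\neg f_t\qquad\text{for every }t\in X_0 .
\end{equation}
By Lemma \ref{lem:cost}(iii), $c_{\RR'}(P')\ge x/2-3x/16>x/4$. Since $P'=P'[a,b]$, Lemma \ref{lem:cost}(iv) gives a piece $J_l$ with $c_{\RR'}(P'[a_l,a_{l+1}])\ge x/(4C)$. The right subtree is the tree of height $h-1$ given by induction for $(\RR',P',J_l)$. Let $X_1$ be its set of times.

Every leaf $v$ on the right has $\RR_v\supseteq\RR'$ and $P_v\supseteq P'$. So \eqref{eq:forced} gives the second condition of Definition \ref{def:tree} at the root. By \eqref{eq:var} and \eqref{eq:piece},
\[
\Var(X_0\cup X_1)\le\big(\tfrac18+\tfrac18+1\big)(b-a)^\gamma\le2|I|^\gamma .
\]

If $h$ is odd, we reverse time and exchange the two truth values. That is, we take the greatest $i$ with $c(P^*+\neg f_{a_i})<x/2$ and find $j\ge i$ with $c(P^*[a_j,a_{j+1}])\ge x/(2C)$. We build the left subtree in $J_j$, refute the positions $P^*[t,a_{j+1}]$ for $t\in X_0$, and put $P'=P^*+\neg f_{a_{j+1}}$. Then $\RR'$ refutes $P'+f_t$ for all $t\in X_0$, and all the estimates are unchanged.
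\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compress}]
By Lemma \ref{lem:notree}, the hypothesis of Lemma \ref{lem:tree} fails for $h=k$, $\RR=\RR_0$, $P=\emptyset$ and $I=[0,T]$. With \eqref{eq:root} this gives $c_{\RR_0}(\emptyset)\le (4C)^kZT^\gamma+2$. By \eqref{eq:T},
\[
\log c_{\RR_0}(\emptyset)=O\big(k/\gamma+B\log S+\gamma S\log N\big).
\]
Since $k=O(S^{1-1/(d+1)}\log(NS))$, this is $O(S^{1-1/(2d+2)}\log(NS))$. Now apply Lemma \ref{lem:translate}.
\end{proof}

\section{A length lower bound for refutations with small lines}\label{sec:length}

\begin{theorem}\label{thm:length}
Fix $\eta>0$ and $d,p\geq 1$. Let $H$ be a $3$-regular $\eta$-expander with $N$ edges, where $N$ is large, and let $\chi$ be odd. Every depth-$d$ refutation of $\Ts(H,\chi)$ whose lines have size at most $N^p$ has at least $\exp(N/(\log N)^{O(1)})$ lines.
\end{theorem}

\subsection{Matchings in a blown-up expander}

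Let $G$ be a $3$-regular expander on $n$ vertices, with an absolute expansion constant and one distinguished vertex. Such graphs exist for all large even $n$. To form the graph $\Gamma_\ell$, replace each vertex of $G$ by a \dfn{cloud} of $\ell$ vertices, using $\ell+1$ for the distinguished vertex. Join two vertices if they lie in the same cloud or in adjacent clouds. Then $\Gamma_\ell$ has an odd number of vertices and maximum degree at most $4\ell$.

\begin{lemma}\label{lem:family}
There is an absolute constant $\delta>0$ such that, for large $n$, there is a non-empty family $\HH$ of matchings of $\Gamma_4$ with the following properties. It is closed under subsets. If $\alpha\in\HH$ has size at most $\delta n$ and misses a vertex $u$, then $\alpha\cup\{uv\}\in\HH$ for some $v$.
\end{lemma}

\begin{proof}
Take the family of Theorem \ref{thm:width} for $G$, with charge $1$ only at the distinguished vertex. In each cloud choose three distinct \emph{ports}, one for each incident edge of $G$. For a member $\xi$ of the family, define a set of edges $M(\xi)$ as follows. Each cloud whose three edges are assigned by $\xi$ contributes the edges joining the two ports of $e$, for its incident edges $e$ with $\xi(e)=1$. An even number of its vertices remain, because $\xi$ satisfies the parity constraint. The cloud also contributes a fixed perfect matching of these vertices. The set $M(\xi)$ is a matching.

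Let $\HH$ consist of all subsets of the matchings $M(\xi)$. If $\alpha\subseteq M(\xi)$, we may shrink $\xi$ to at most $3|\alpha|$ variables while keeping $\alpha\subseteq M(\xi)$. We then extend $\xi$ to the three edges at the cloud of $u$.
\end{proof}

For $\ell=\ell'+5m$, an \dfn{$m$-restriction} of $\Gamma_\ell$ is a matching with exactly $m$ edges inside each cloud and exactly $m$ edges between each two adjacent clouds. The vertices it misses induce a copy of $\Gamma_{\ell'}$.

Two matchings are \dfn{compatible} if their union is a matching. An \dfn{$s$-DNF} is a list of matchings of size at most $s$, called \emph{terms}. We consider procedures that \emph{query} vertices. The answer to a query is an edge covering the vertex, and it must be compatible with the matching that the procedure currently holds.

For an $s$-DNF $F$ and a matching $\kappa$, the \dfn{canonical procedure} $\Can(F,\kappa)$ repeats the following stage. Let $\theta$ be the first term compatible with $\kappa$. If there is none, output $0$. If $\theta\subseteq\kappa$, output $1$. Otherwise put $\sigma=\theta\setminus\kappa$, query all vertices of $\sigma$, and add the set $\tau$ of answers to $\kappa$.

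Fix an integer $w\geq1$. A \dfn{long run} is a sequence $\sigma_1,\tau_1,\dots,\tau_{j-1},\sigma_j$ that can arise in the first $j$ stages and has $\sum_i|\sigma_i|\ge w$. If there is no long run, the procedure makes fewer than $2w$ queries.

For a list of DNFs and a matching $\rho$, the \dfn{common procedure} starts with $\pi=\emptyset$ and holds the matching $\rho\cup\pi$. As long as some $\Can(F,\rho\cup\pi)$ has a long run, it takes the first such $F$ and its first long run, in a fixed order. It is \emph{charged} $\sum_i|\sigma_i|$. It then queries all vertices of the $\sigma_i$ and $\tau_i$ of this run, and adds the answers to $\pi$. These answers need not agree with the $\tau_i$. When no long run is left, it outputs $\pi$.

We call $\rho$ \dfn{$D$-bad} if, for some answers, the total charge reaches $D$. The matching $\tau_i$ covers $\sigma_i$ and has at most $4|\sigma_i|$ vertices. So if $\rho$ is not $D$-bad, the common procedure makes fewer than $4D$ queries. The next lemma is proved in Appendix \ref{app:switch}.

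\begin{lemma}[multi-switching]\label{lem:switch}
Let $1\le D\le n$, $m\ge60\,s\,(n/D)(4\ell')^8$ and $\ell=\ell'+5m$. For every list of at most $2^w$ $s$-DNFs over $\Gamma_\ell$, a uniformly random $m$-restriction is $D$-bad with probability at most $2^{-D}$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:length}}

Fix a refutation as in the theorem. For a line $A$, let $\Lambda_A$ be the set of subformulas of $A$ and of the premises from which $A$ was inferred. Choose an integer $w=\Theta(\log N)$ such that $w\ge\log N$ and each $\Lambda_A$ contains at most $2^w$ disjunctions. Put $\ell_d=4$, and for $i=d,\dots,1$ put
\[
m_i=120\,w^{2d}(4\ell_i)^8,\qquad \ell_{i-1}=\ell_i+5m_i .
\]
Then $\ell_0=(\log N)^{O(1)}$. By Theorem \ref{thm:minor}, we can choose an even $n=\Theta(N/(\ell_0^2\log N))$ such that $\Gamma=\Gamma_{\ell_0}$ is a minor of $H$ and has fewer than $N$ edges. Let $D_i=n/w^{2(d-i)+1}$ for $1\le i\le d$.

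\paragraph{From matchings to assignments.}
As $\Gamma$ is a minor of $H$, there are disjoint trees $Y_u\subseteq H$ for $u\in V(\Gamma)$, and an edge of $H$ between $Y_u$ and $Y_v$ for each $uv\in E(\Gamma)$. Root the trees. Let $Q_{uv}$ be the path between the two roots that uses $Y_u$, the connecting edge and $Y_v$.

The number of roots is odd and $H$ is connected. So some $x^0\in\{0,1\}^{E(H)}$ violates exactly the parity constraints at the roots. For a matching $\mu$ of $\Gamma$, let $x(\mu)$ be $x^0$ flipped along the paths $Q_{uv}$ with $uv\in\mu$. Then $x(\mu)$ violates exactly the constraints at the roots of those $Y_u$ for which $\mu$ misses $u$.

All the paths $Q_{uv}$ through a given edge $e$ of $H$ share an index $u$. So there is a procedure $\TT_{x_e}$ that computes $x(\mu)_e$ with at most one query to $\mu$.

\paragraph{Evaluations.}
For $i=1,\dots,d$, let $\rho_i$ be a uniformly random $m_i$-restriction of the copy of $\Gamma_{\ell_{i-1}}$ left by $\rho_1,\dots,\rho_{i-1}$. Write $\rho_{\le i}=\rho_1\cup\dots\cup\rho_i$ and $\rho=\rho_{\le d}$. The matching $\rho$ leaves a copy of $\Gamma_4$, on which we take the family $\HH$ of Lemma \ref{lem:family}.

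Let $\Lambda$ be one of the sets $\Lambda_A$. An \dfn{evaluation} of $\Lambda$ is given by matchings $\pi_1,\dots,\pi_d$, and assigns a procedure $\TT_E$ with fewer than $2w$ queries to each $E\in\Lambda$. It is defined by induction on depth. The procedures for variables were given above, $\TT_\bot$ outputs $0$, and $\TT_{\neg E}$ is $\TT_E$ with the output flipped.

For a disjunction $E$ of depth $i$, let $F_E$ be the $2w$-DNF that lists all sets of answers on which $\TT_{E'}$ outputs $1$, for all inputs $E'$ of $E$. These DNFs depend only on $\rho_1,\dots,\rho_{i-1}$ and $\pi_1,\dots,\pi_{i-1}$. We require $\pi_i$ to be a possible output of the common procedure for these DNFs and $\rho_{\le i}$, with $|\pi_i|<4D_i$. We then set
\[
\TT_E=\Can(F_E,\rho_{\le i}\cup\pi_i).
\]

Say that $\rho$ is \emph{good} for $\Lambda$ if, for each $i$ and each permitted choice of $\pi_1,\dots,\pi_{i-1}$, the matching $\rho_{\le i}$ is not $D_i$-bad for the DNFs of depth $i$. Fix $\rho_1,\dots,\rho_{i-1}$. The number of choices of $\pi_1,\dots,\pi_{i-1}$ is at most
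\[
\prod_{j<i}N^{4D_j}\le2^{8D_i/w}\le2^{D_i/2}.
\]
For each choice, discard the terms incompatible with $\rho_{\le i-1}$ and remove the edges of $\rho_{\le i-1}$ from the other terms. This does not affect the procedures, and Lemma \ref{lem:switch} applies to $\rho_i$ with $s=2w$ and $D=D_i$. So $\rho$ fails to be good for $\Lambda$ with probability at most $d\,2^{-D_1/2}$.

Suppose that the refutation has fewer than $2^{D_1/2}/d$ lines. Then we can fix $\rho_1,\dots,\rho_d$ such that $\rho$ is good for every $\Lambda_A$. We derive a contradiction, which proves the theorem since $D_1=N/(\log N)^{O(1)}$.

\paragraph{Values.}
We answer queries from $\mu=\rho\cup\alpha$, where $\alpha\in\HH$. When a queried vertex is missed by $\mu$, we extend $\alpha$ by Lemma \ref{lem:family}. The size of $\alpha$ will always be $O(D_d+w)=o(n)$, so this is possible.

Consider an evaluation \emph{inside} $\mu$, meaning that $\pi_1,\dots,\pi_d\subseteq\mu$. Say that $E$ \emph{has value $b$} if $\TT_E$, answered from $\mu$, queries only covered vertices and outputs $b$. Values persist when $\alpha$ grows. We need two facts.

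\begin{enumerate}
\item[(a)] \emph{If a disjunction has a value, then this value is $1$ if and only if one of its inputs has value $1$.}

Indeed, some input of $E$ has value $1$ exactly when $\mu$ includes a term of $F_E$. If $\TT_E$ outputs $1$, then $\mu$ includes a term. If it outputs $0$, then no term is compatible with $\mu$. It follows that whenever $E$, $E'$ and $E\vee E'$ all have values, these obey the truth table of $\vee$.

\item[(b)] \emph{If a formula has a value in each of two evaluations inside $\mu$, then the two values agree.}

We use induction on the formula; only disjunctions need an argument. Suppose that $E$ has value $1$ in the first evaluation and $0$ in the second. By (a), some input $E'$ has value $1$ in the first. Extend $\alpha$ by fewer than $2w$ edges so that $E'$ has a value in the second. By induction this value is $1$, contradicting (a). The whole induction adds at most $2wd$ edges to $\alpha$.
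\end{enumerate}

\paragraph{Walking back through the refutation.}
Call a line $A$ \emph{false} if there are $\alpha\in\HH$ with $|\alpha|\le 8D_d+2w$ and an evaluation of $\Lambda_A$ inside $\rho\cup\alpha$ in which $A$ has value $0$.

Since $\rho$ is good, we can obtain an evaluation of any $\Lambda_A$ inside $\mu$ by running the common procedures for $i=1,\dots,d$. This adds at most $\sum_i4D_i\le8D_d$ edges to $\alpha$. In particular the line $\bot$ is false. Let $A$ be the first false line, and fix $\alpha$ and an evaluation witnessing this.

Suppose that $A$ is a clause of the constraint at a vertex $y$ of $H$. Extend $\alpha$ so that the variables of $A$ have values and, if $y$ lies in some $Y_u$, so that $u$ is covered. The assignment $x(\mu)$ satisfies the constraint at $y$. So a literal of $A$ has value $1$, contradicting (a).

Hence $A$ was inferred by a substitution instance of a rule. Extend $\alpha$ by $O(w)$ edges so that the instances of all subformulas of the rule have values. These values respect $\bot$, $\neg$ and $\vee$. The rule is sound, so some premise $A'$ has value $0$. Extend $\alpha$ again to obtain an evaluation of $\Lambda_{A'}$ in which $A'$ has a value. By (b) this value is $0$.

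Now keep only those edges of $\alpha$ that belong to the new $\pi_1,\dots,\pi_d$ or answer a query of the new $\TT_{A'}$. At most $8D_d+2w$ edges remain. So the earlier line $A'$ is false, a contradiction. \qed

\section{Space lower bounds for Tseitin $3$-CNFs}\label{sec:main}

\begin{theorem}\label{thm:main}
Fix $\eta>0$ and $d\ge1$. Let $H$ be a $3$-regular $\eta$-expander with $N$ edges, where $N$ is large, and let $\chi$ be odd. Every depth-$d$ Frege refutation of $\Ts(H,\chi)$ has total space at least
\[
N^{1+\frac1{2d+1}}\big/(\log N)^{O(1)}.
\]
\end{theorem}

\begin{proof}
Let $L$ be the total space. We may assume that $L\le N^2$. Theorem \ref{thm:compress} gives a refutation of constant depth with $\exp(O(L^{(2d+1)/(2d+2)}\log N))$ lines, each of size $N^{O(1)}$. By Theorem \ref{thm:length},
\[
L^{\frac{2d+1}{2d+2}}\ge N/(\log N)^{O(1)}.\qedhere
\]
\end{proof}

The excess in the exponent has the right order of magnitude, as the next result shows (see Appendix \ref{app:upper} for the proof).

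\begin{proposition}\label{prop:upper}
There is a constant $c_0$, depending only on the Frege system, such that for each fixed $r\ge1$ every unsatisfiable CNF in $N$ variables has a refutation of depth $r+c_0$ in total space $O(N^{1+1/r})$.
\end{proposition}

Hence, for every large constant $d$, Tseitin formulas on expanders have total space $N^{1+\Theta(1/d)}$ at depth $d$. Moreover, for every $d$, they need polynomially less total space at depth $2d+2+c_0$ than at depth $d$.

We leave two questions open. The first is the constant in the exponent, where our bounds differ by a factor of about two. The second is whether Theorem \ref{thm:main} holds for the random $3$-CNFs of \cite{BBG17}. The restrictions of Section \ref{sec:length} do not apply to them. By Theorem \ref{thm:compress}, it would be enough to prove that their bounded-depth refutations with lines of polynomial size have $\exp(N^{1-o(1)})$ lines.

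\appendix

\section{Proof of Lemma \ref{lem:switch}}\label{app:switch}

We use Razborov's encoding method, in the version for matchings described in \cite{Bea94}.

Let $\rho$ be $D$-bad. Fix an execution of the common procedure up to the moment when the total charge first reaches some $z\ge D$. Consider in order all the stages of all the long runs chosen. Each stage has a term $\theta$, a current matching $\kappa$, and $\sigma=\theta\setminus\kappa$. Here $\kappa$ consists of $\rho$, the current $\pi$, and the earlier sets $\tau$ of the same run.

Within a run, $\kappa$ grows and covers the earlier sets $\sigma$. After a run, $\pi$ covers all its sets $\sigma$ and $\tau$. So the set $\sigma$ of any stage is vertex-disjoint from $\rho$, from all earlier sets $\sigma$ and $\tau$, and from all answers added to $\pi$ earlier. In particular, the union $\rho^*$ of $\rho$ and all the sets $\sigma$ is a matching with $z$ more edges than $\rho$.

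\paragraph{Recovering $\rho$ from $\rho^*$.}
The decoder goes through the stages in order. At each stage it knows $\pi$ and the earlier sets $\sigma$ and $\tau$. It is told the DNF $F$ at the start of each run.

Remove the earlier sets $\sigma$ from $\rho^*$, and add $\pi$ and the earlier sets $\tau$ of the current run. The result is the union of $\kappa$ with the present and later sets $\sigma$, and it is a matching. It includes $\theta$. It includes no earlier term of $F$, as those are incompatible with $\kappa$. So the decoder finds $\theta$.

For each edge of $\sigma$, the decoder is told its place in $\theta$. It is also told whether this edge ends the run, ends only the stage, or does neither. This is one of $3s$ options per edge.

The decoder is then told the answers in $\tau$ or, at the end of a run other than the last, the answers added to $\pi$. Each answer joins a known vertex to a neighbor that is missed by $\rho$ and by all later sets $\sigma$. The decoder knows the union of $\rho$ and the later sets $\sigma$. So each answer is one of at most $4\ell'$ known options.

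There are at most $2z$ answers in the sets $\tau$ and at most $4z$ answers in $\pi$. There are at most $z/w$ runs, so at most $2^z$ choices for their DNFs. At the end the decoder knows all the sets $\sigma$, and hence $\rho$. Therefore each $\rho^*$ arises from at most $(6s(4\ell')^6)^z$ bad restrictions.

\paragraph{Counting the matchings $\rho^*$.}
The \emph{type} of an edge is the cloud, or pair of clouds, containing its ends. There are $5n/2$ types. The number of ways to distribute $z$ extra edges among them is at most
\[
\binom{z+5n/2}{z}\le\Big(e+\frac{5en}{2z}\Big)^z\le\Big(\frac{10n}{D}\Big)^z .
\]
Consider the matchings with prescribed numbers of edges of each type, all at least $m$. Each of them extends by one edge of a given type in at most $(\ell'+1)^2$ ways, and each extension arises more than $m$ times. So raising one prescribed number by one multiplies the count by at most $(\ell'+1)^2/m$.

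Since $(\ell'+1)^2\le(4\ell')^2/4$, the fraction of $m$-restrictions that are $D$-bad is at most
\[
\sum_{z\ge D}\Big(6s(4\ell')^6\cdot\frac{10n}{D}\cdot\frac{(\ell'+1)^2}{m}\Big)^z\le\sum_{z\ge D}4^{-z}\le2^{-D}.
\]
This proves the lemma. \qed

\section{Proof of Proposition \ref{prop:upper}}\label{app:upper}

As in the linear upper bound for Frege \cite{ABRW02}, we rule out the assignments one at a time. We identify assignments with the integers $0,\dots,2^N-1$, where $x_1$ is the most significant bit.

\paragraph{Comparison formulas.}
We claim that for $N\le m^r$ and $0\le a\le2^N$, the function $[x\ge a]$ has a monotone formula over unbounded $\wedge$, $\vee$ and constants, of depth at most $r+1$ and size $O(rmN)$, with either connective on top.

The case $a=2^N$ is a constant. Otherwise split the bits into at most $m$ consecutive blocks $x^1,x^2,\dots$, each of length at most $m^{r-1}$. Let $U_j$ be the disjunction of the variables before block $j$ at which $a$ has a $0$. Let $V_j$ be the conjunction of those at which $a$ has a $1$. Then
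\[
[x\ge a]=\bigwedge_j\big(U_j\vee[x^j\ge a^j]\big)=\bigvee_j\big(V_j\wedge[x^j\ge a^j+\epsilon_j]\big),
\]
where $\epsilon_j=0$ for the last block and $\epsilon_j=1$ for the others. For $r=1$, the inner comparisons are variables or constants. For $r>1$ we recurse, choosing the top connective of each inner formula so that it merges with its parent. Each level of the recursion adds $O(mN)$ to the size, which proves the claim.

Take $m=\lceil N^{1/r}\rceil$, and write each unbounded conjunction as a negated disjunction of negations. This gives formulas $G_a$ for $[x\geq a]$ of depth at most $r+1$ and size $O(N^{1+1/r})$.

Say that a partial assignment \emph{evaluates} a formula if it fixes its value by propagating constants upwards. Since $G_a$ comes from a monotone formula, every partial assignment that makes it a constant function evaluates it.

\paragraph{Evaluating a formula in small space.}
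Let $R$ be a clause, and suppose that the minimal assignment falsifying $R$ evaluates a formula $\Phi$ of size $s$ to true. Then $R\vee\Phi$ has a derivation in total space $O(s+N\log (2s))$, whose depth exceeds that of $\Phi$ by a constant depending only on the Frege system.

To see this, derive $R\vee E$ or $R\vee\neg E$ recursively for the subformulas $E$ that the evaluation uses. For a variable this takes space $O(N)$, building up $R$ one literal at a time. When both sides of a binary $\vee$ are needed, treat the larger side first. Then $O(\log (2s))$ lines are pending at any time, and they concern disjoint subformulas.

\paragraph{The refutation.}
We derive $G_0,G_1,\dots,G_{2^N}=\bot$ in turn, keeping only the latest one. The empty assignment evaluates $G_0$ to true.

Given $G_a$, load a clause $A$ of $\phi$ falsified by $a$, and let $\Phi=\neg G_a\vee\neg A\vee G_{a+1}$. Let $R_i$ be the clause stating that $x$ differs from $a$ in one of the first $i$ bits, with $R_0=\bot$. Let $R'_i$ be $R_i$ with its last literal complemented.

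The assignment falsifying $R_N$ falsifies $A$. The assignment falsifying $R'_i$ forces either $x<a$ or $x\ge a+1$. So all these assignments evaluate $\Phi$ to true. Derive $R_N\vee\Phi$. For $i=N,\dots,1$, derive $R'_i\vee\Phi$, combine it with $R_i\vee\Phi$ to get $R_{i-1}\vee\Phi$, and erase the two premises. This yields $\Phi$, and hence $G_{a+1}$.

The total space is $O(N^{1+1/r}+N\log N)=O(N^{1+1/r})$, and the depth is at most $r+c_0$. \qed

\end{document}
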